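\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\FFbar}{\overline{\mathbb F}}
\newcommand{\Kbar}{\overline K}
\newcommand{\calG}{\mathcal G}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\p}{\mathfrak p}
\newcommand{\G}{\mathbf G}
\newcommand{\T}{\mathbf T}
\newcommand{\conn}{\mathrm{conn}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sym}{Sym}
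\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\li}{li}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title[Splitting of reductions over a global field]{The splitting of reductions of an abelian variety\\ over a global field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14K15; Secondary 11G10, 11F80}

\begin{abstract}
Let $A$ be an absolutely simple abelian variety over a global field $K$, with connected $\ell$-adic monodromy groups. We determine how the reduction $A_v$ splits up to isogeny for almost all places $v$. This extends a theorem of Zywina, which concerns number fields and assumes the Mumford--Tate conjecture; we assume no conjecture. Over function fields the answer takes a new form. The places of simple reduction always have a rational density, but it can be $0$ when $\End(A)=\ZZ$, and it can lie strictly between $0$ and $1$ over every finite extension of $K$. In each characteristic $p$, the analogue of the conjecture of Murty and Patankar holds for all non-isotrivial $A$ of dimension $g$ if and only if $g=1$ or $g$ is a prime other than $7$.
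\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a non-zero abelian variety over a global field $K$. Each finite place $v$ of good reduction gives an abelian variety $A_v$ over the residue field $\FF_v$, and we ask how $A_v$ decomposes up to isogeny. Density means natural density for number fields and Dirichlet density for function fields, and ``almost all'' means all outside a set of density $0$. Write $\calV$ for the set of places of good reduction at which $A_v$ is simple. Our starting point is a conjecture of Murty and Patankar \cite{MP}, as amended by Zywina \cite{Zyw}.

\begin{conj}[Murty--Patankar]\label{C:MP}
Suppose that $K$ is a number field and that $A$ is absolutely simple. Over a suitable finite extension of $K$, the set $\calV$ has a density, and this density is $1$ exactly when $\End(A_{\Kbar})$ is commutative.
\end{conj}

For a prime $\ell\neq\operatorname{char}K$, let $\G_\ell$ be the Zariski closure of the image of the Galois representation $\rho_\ell$ on $V_\ell(A)$. There is a smallest finite extension $K_A^\conn$ of $K$ over which $\G_\ell$ becomes connected, and it is independent of $\ell$ \cite{LP}. When $A$ is absolutely simple and $K_A^\conn=K$, we put
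\[
D=\End(A)\otimes\QQ,\qquad E=\text{the center of }D,\qquad m=[D:E]^{1/2}.
\]
For number fields, Zywina \cite[Theorem~1.2]{Zyw} proved that $A_v$ is isogenous to an $m$-th power $B^m$ for almost all $v$. He also proved that $B$ is almost always absolutely simple if the Mumford--Tate conjecture holds for $A$.

We treat all global fields. Call an absolutely simple $A$ \textsf{minuscule} if the Weyl group of $\G_\ell^\circ$ is transitive on the weights of each irreducible constituent of $V_\ell(A)\otimes\Qbar_\ell$. This does not depend on $\ell$ (\S\ref{SS:weights}).

\begin{thm}\label{T:main}
Let $A$ be an absolutely simple abelian variety over a global field $K$ with $K_A^\conn=K$.
\begin{enumerate}
\item Let $v$ be any place of good reduction, of residue characteristic $p$. If $D$ splits at the places of $E$ above $p$, then $A_v$ is isogenous to $B^m$ for some abelian variety $B/\FF_v$.
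\item Suppose that $K$ is a number field, or that $K$ is a function field and $A$ is ordinary. Then for almost all $v$, $A_v$ is isogenous to $B^m$ with $B/\FF_v$ absolutely simple.
\item For every $i\geq1$, the set of $v$ such that $A_v$ is isogenous to the $i$-th power of an absolutely simple abelian variety has a density $\delta_i$, and $\delta_i$ is rational.
\item If $A$ is minuscule, then $\sum_{i\mid m}\delta_i=1$. Otherwise $A_v$ has two non-isogenous simple factors for almost all $v$.
\end{enumerate}
\end{thm}

Over a number field, part (i) applies to all but finitely many places.

\begin{cor}\label{C:main}
In the setting of Theorem~\ref{T:main}, the set $\calV$ has the rational density $\delta_1$. If $\End(A)$ is commutative, then this density is $1$ when $A$ is minuscule and $0$ when it is not.
\end{cor}

The statement of Conjecture~\ref{C:MP} makes sense over function fields, and we find exactly the dimensions in which it is true. We call $A$ \textsf{isotrivial} if $A_{\Kbar}$ is isogenous to an abelian variety defined over a finite field. Such varieties have to be set aside in (ii) below, as a supersingular elliptic curve shows.

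\begin{thm}\label{T:dim}
Fix a prime $p$ and an integer $g\geq1$. Let $A$ range over the absolutely simple abelian varieties of dimension $g$ over global fields $K$ of characteristic $p$ with $K_A^\conn=K$.
\begin{enumerate}
\item The set $\calV$ has density $1$ for every $A$ with $\End(A)$ commutative if and only if $g\in\{1,4\}$ or $g$ is a prime other than $7$.
\item The equivalence in Conjecture~\ref{C:MP} holds for every non-isotrivial $A$ if and only if $g=1$ or $g$ is a prime other than $7$.
\end{enumerate}
\end{thm}

In the remaining dimensions no extension of $K$ repairs the statement.

\begin{thm}\label{T:examples}
Fix a prime $p$. Each of the following is realized by a non-isotrivial absolutely simple abelian variety $A$ over a global field $K$ of characteristic $p$ with $K_A^\conn=K$, and remains true over every finite extension of $K$.
\begin{enumerate}
\item The dimension of $A$ is $7$, or is any given composite number $g\geq6$; the ring $\End(A)$ is commutative; and $\calV$ is empty.
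\item We have $\End(A)=\ZZ$, and almost every $A_v$ has exactly $s$ simple factors up to isogeny, where $s\geq2$ is any given integer.
\item We have $\dim A=4$ and $m=2$, and $A_v$ is absolutely simple for all but finitely many $v$.
\item We have $\dim A=4$ and $m=2$, and the density of $\calV$ lies strictly between $0$ and $1$.
\end{enumerate}
\end{thm}

\subsection{The Galois group of Frobenius polynomials}
Let $P_v(x)\in\ZZ[x]$ be the characteristic polynomial of the Frobenius of $A_v$, and let $\calW_v\subseteq\Qbar$ be its set of roots. Over function fields, Theorem~\ref{T:main} rests on the next result, in which $A$ need be neither simple nor minuscule. Let $X$ be the character group of a maximal torus of $\G_\ell$, let $W$ be the Weyl group, and let $\Omega\subseteq X$ be the set of weights of $V_\ell(A)$.

\begin{thm}\label{T:Galois}
Let $A$ be a non-zero abelian variety over a global function field $K$ with $K_A^\conn=K$. There are a number field $k_A$ and a finite group $\Pi\supseteq W$ of automorphisms of the root datum of $\G_\ell$, preserving $\Omega$ and the multiplicities, with the following properties.
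\begin{enumerate}
\item For each number field $L\supseteq k_A$ and almost all $v$, we have
\[
\Gal(\QQ(\calW_v)/\QQ)\cong\Pi\quad\text{and}\quad\Gal(L(\calW_v)/L)\cong W.
\]
\item For almost all $v$, $A_v$ is isogenous to $\prod_O B_O^{i_O}$, where $O$ runs over the $\Pi$-orbits in $\Omega$ and the $B_O$ are absolutely simple and pairwise non-isogenous. If $m_O$ is the multiplicity of the weights in $O$, then $2i_O\dim B_O=m_O|O|$. When $A$ is ordinary, $i_O=m_O$.
\end{enumerate}
\end{thm}

\subsection{Earlier work}
Before \cite{Zyw}, cases of Conjecture~\ref{C:MP} were proved by Chavdarov \cite{Chv}, by Murty and Patankar \cite{MP}, and by Achter \cite{Ach09,Ach12}. Chavdarov also treated families over finite fields with full symplectic monodromy. These results require the monodromy group to be known in advance. For number fields and $m>1$, Florit \cite{Flo} showed that $A_v$ is not simple at the places allowed in Theorem~\ref{T:main}(i); we show that it is an $m$-th power.

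Pink \cite{Pink} proved that abelian varieties over number fields are minuscule, and Zarhin \cite{Zar} proved it for ordinary ones in characteristic $p$. Zarhin conjectured it in general. Broe and Jiang \cite{BJ} recently verified his conjecture in dimension at most $4$, as part of a classification of the endomorphism algebras and monodromy groups of fourfolds. B\"ultel \cite{Bul} disproved it, using deformations and multilinear constructions on unitary Shimura varieties. Further counterexamples, including sixfolds due to B\"ultel, are listed in \cite[\S1.1]{BJ}. Thus the existence of non-minuscule abelian varieties is known. For Theorems~\ref{T:dim} and~\ref{T:examples} we need exact control of their dimensions and endomorphism algebras, for every $p$.

\subsection{Overview}
After some background in \S\ref{S:background}, we use Lafforgue's companions in \S\ref{S:classes} to compare Frobenius conjugacy classes for different $\ell$. In \S\ref{S:local} we prove Theorem~\ref{T:Galois} with the sieve of \cite{JKZ} and \cite{Zyw}. Theorem~\ref{T:main} is proved in \S\ref{S:main}; the densities $\delta_i$ turn out to be volumes in a $p$-adic monodromy group. In \S\ref{S:dim} we prove the positive half of Theorem~\ref{T:dim}. In \S\ref{S:tensor} we show that twisted tensor powers of a Tate module come from abelian varieties when their slopes allow it, and in \S\ref{S:examples} we deduce Theorem~\ref{T:examples}.

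Most of the paper concerns function fields. For number fields, the removal of the Mumford--Tate conjecture is a short consequence of the recent zero-free half-plane for Dedekind zeta functions. That theorem, which we cite from a preprint, is used only in \S\ref{SS:number fields}. Neither Theorem~\ref{T:main}(i) nor any result in characteristic $p$ depends on it.

\section{Abelian varieties and monodromy groups: background}\label{S:background}

\subsection{Weil numbers}\label{SS:Weil}
Let $q$ be a power of $p$. A \textsf{Weil $q$-number of weight $i$} is an algebraic number $\gamma$ that is a unit away from $p$ and whose complex absolute values all equal $q^{i/2}$. Its \textsf{slope} at a $p$-adic valuation $w$ is $s_w(\gamma)=w(\gamma)/w(q)$. By Kronecker's theorem, two Weil $q$-numbers with the same weight and the same slope at every $w$ differ by a root of unity.

We recall Honda--Tate theory \cite{Tate}. Let $\pi$ have weight $1$ and slopes in $[0,1]$. Up to isogeny there is a unique simple abelian variety $B_\pi/\FF_q$ with $\pi$ as a Frobenius eigenvalue. Its endomorphism algebra is central over $\QQ(\pi)$. The invariants are $s_w(\pi)[\QQ(\pi)_w:\QQ_p]$ at $w\mid p$, $1/2$ at real places, and $0$ elsewhere. Let $\ind(\pi)$ be their least common denominator. The characteristic polynomial of $B_\pi$ is the minimal polynomial of $\pi$ raised to the power $\ind(\pi)$. Divisibility of characteristic polynomials corresponds to being an isogeny factor.

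Suppose a number field $F$ acts, up to isogeny, on an abelian variety $B$ in characteristic $p$. For a place $w\mid p$ of $F$, the \textsf{slopes of $B$ at $w$} are the slopes of $B[w^\infty]$. Over $\FF_q$ they are the slopes, at a valuation extending $w$, of the roots of the $F$-linear characteristic polynomial of Frobenius, each root being counted $[F_w:\QQ_p]$ times. A slope times its multiplicity is an integer. Over a global function field, $B$ and $B_v$ have the same slopes for all but finitely many $v$.

\subsection{Monodromy groups}
From now until the end of \S\ref{S:dim} we assume that $K_A^\conn=K$. Let $\chi$ be the character of $\G_\ell$ given by the Weil pairing, so that $\chi(\rho_\ell(\Frob_v))=|\FF_v|$. Let $\Phi_v\subseteq\Qbar^\times$ be the group generated by $\calW_v$.

\begin{prop}\label{P:basic}\hfill
\begin{enumerate}
\item The group $\G_\ell$ is reductive with commutant $\End(A)\otimes\QQ_\ell$, and $\End(A)=\End(A_{\Kbar})$.
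\item The rank of $\G_\ell$ is independent of $\ell$. The set $\calS_A$ of places of good reduction for which $\Phi_v$ is free of this rank has density $1$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) is due to Faltings \cite{Fal} and to Zarhin and Mori \cite[XII.2.5]{MB}; its last assertion follows from connectedness. Part (ii) is Serre's theorem on Frobenius tori; see \cite[Theorem~1.2]{LP} and \cite[\S5]{Chin}.
\end{proof}

For $v\in\calS_A$ with $v\nmid\ell$, the semisimple element $\rho_\ell(\Frob_v)$ generates a Zariski dense subgroup of a maximal torus. Evaluation at it identifies $X$ with $\Phi_v$ and $\Omega$ with $\calW_v$, respecting multiplicities. In particular, $\G_\ell$ is split if $\ell$ splits completely in $\QQ(\calW_v)$.

\begin{lemma}\label{L:absolute}
If $v\in\calS_A$ and $\pi\in\calW_v$, then $B_\pi$ is absolutely simple.
\end{lemma}
\begin{proof}
Since $\Phi_v$ is torsion-free, distinct conjugates of $\pi$ have distinct $j$-th powers for every $j\geq1$. So $\QQ(\pi^j)=\QQ(\pi)$, hence $\ind(\pi^j)=\ind(\pi)$ and $\dim B_{\pi^j}=\dim B_\pi$.
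\end{proof}

\subsection{Weights}\label{SS:weights}
Let $A$ be absolutely simple of dimension $g$, and put $e=[E:\QQ]$. By Proposition~\ref{P:basic}(i),
\begin{equation}\label{E:decomp}
V_\ell(A)\otimes\Qbar_\ell=\bigoplus_{\sigma\colon E\to\Qbar_\ell}U_\sigma^{\oplus m},\qquad 2g=emn,
\end{equation}
where the $U_\sigma$ are irreducible, pairwise non-isomorphic, and of a common dimension $n$. The $E$-linear characteristic polynomial of Frobenius is $Q_v^m$ for some $Q_v\in E[x]$. The characteristic polynomial on $U_\sigma$ is $\sigma(Q_v)$, and $P_v=\prod_\sigma\sigma(Q_v)^m$. Since the $U_\sigma$ are pairwise non-isomorphic, the Frobenius traces on $U_\sigma$ generate $\sigma(E)$.

By Albert's classification, either $E$ is totally real and $m\leq2$, or $E$ is a CM field. In characteristic $p$, Grothendieck's theorem on complex multiplication \cite{Oort} shows that an abelian variety is isotrivial exactly when $\G_\ell$ is a torus. For our $A$ this means $n=1$.

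The weights of an irreducible representation form a single Weyl orbit if and only if none of them is the midpoint of two distinct ones. Indeed, an orbit lies on a sphere, and if there are several orbits then some root string has at least three terms \cite[VIII, \S7.3]{Bou}. For $v\in\calS_A$ this is a condition on the roots of $Q_v$. It therefore depends on neither $\ell$ nor $\sigma$.

\begin{lemma}\label{L:weights}
Let $A$ be absolutely simple.
\begin{enumerate}
\item If $A$ is minuscule, then $W$ has $e$ orbits on $\Omega$, namely the sets of weights of the $U_\sigma$. Every weight has multiplicity $m$.
\item If $A$ is not minuscule and $v\in\calS_A$, then $\Gal_\QQ$ is not transitive on $\calW_v$.
\item If $K$ is a number field or $A$ is ordinary, then $A$ is minuscule.
\end{enumerate}
\end{lemma}
\begin{proof}
A highest weight has multiplicity one and determines the representation, which gives (i). For (ii), note that $\Gal_\QQ$ acts linearly on the lattice $\Phi_v$. Some element of $\calW_v$ is the midpoint of two others, and it cannot be conjugate to a vertex of the convex hull of $\calW_v$.

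For number fields, (iii) is \cite[Corollary~5.11]{Pink}. For ordinary $A$ it is due to Zarhin \cite{Zar}, and here is a proof. Take $v\in\calS_A$ with $A_v$ ordinary, and suppose $\pi^2=\pi'\pi''$ with $\pi,\pi',\pi''\in\calW_v$. All slopes are $0$ or $1$, so $\pi$ and $\pi'$ have the same slopes. Hence $\pi'/\pi$ is a root of unity in $\Phi_v$, and $\pi'=\pi$.
\end{proof}

\section{Frobenius conjugacy classes}\label{S:classes}

In this section and the next, $K$ is a function field of characteristic $p$ and $A$ is any non-zero abelian variety with $K_A^\conn=K$. The following proposition replaces both the Mumford--Tate conjecture and the theorem of Noot used in \cite{Zyw}. The argument is that of Chin \cite{Chin} and Drinfeld \cite{Dri18}.

\begin{prop}\label{P:compatible}
There are a root datum with character group $X$ and, for each place $v$ of good reduction, a homomorphism $t_v\colon X\to\Qbar^\times$ with the following property. Take $\ell\neq p$, an embedding $\iota\colon\Qbar\to\Qbar_\ell$, and a maximal torus $\T$ of $\G_\ell$. Then there is an isomorphism of root data $j\colon X\to X(\T)$ such that, for all $v$, the point $\iota\circ t_v\circ j^{-1}$ of $\T(\Qbar_\ell)$ is conjugate to $\rho_\ell(\Frob_v)$ in $\G_\ell(\Qbar_\ell)$.
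\end{prop}
\begin{proof}
A representation $U$ of $\G_\ell$ over $\Qbar_\ell$ is determined by the $\Qbar$-valued function $v\mapsto\iota^{-1}\operatorname{tr}(\Frob_v\mid U)$. Take a second pair $(\ell',\iota')$. If $U$ is irreducible, then there is an irreducible $\ell'$-adic Galois representation with the same trace function, by \cite[Th\'eor\`eme~VII.6]{Laf}. That theorem assumes a determinant of finite order. One arranges this by a twist $\Frob_v\mapsto c^{\deg v}$, where $c$ is algebraic and a unit away from $p$.

Every irreducible $U$ occurs in some $V_\ell(A)^{\otimes a}\otimes(V_\ell(A)^\vee)^{\otimes b}$. Comparing traces, we see that its companion occurs in the corresponding $\ell'$-adic space, and so is a representation of $\G_{\ell'}$. Passing to companions is therefore an isomorphism between the Grothendieck semirings of $\G_\ell$ and $\G_{\ell'}$, and it preserves Frobenius traces.

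For connected reductive groups over an algebraically closed field of characteristic $0$, every isomorphism of Grothendieck semirings is induced by an isomorphism of groups \cite{KLV}. Apply this to models of our groups over $\Qbar$. Characters separate semisimple conjugacy classes, so the resulting isomorphism matches the Frobenius classes. We may thus define $X$ and $t_v$ using any one pair $(\ell,\iota)$.
\end{proof}

For $v\in\calS_A$, the map $t_v\colon X\to\Phi_v$ is an isomorphism. We obtain a homomorphism
\[
\psi_v\colon\Gal_\QQ\to\Aut(X),\qquad\psi_v(\sigma)=t_v^{-1}\circ\sigma\circ t_v.
\]
Its image is isomorphic to $\Gal(\QQ(\calW_v)/\QQ)$ and preserves $\Omega$ and the multiplicities.

\begin{lemma}\label{L:outer}
Each $\psi_v(\sigma)$ is an automorphism of the root datum, and the coset $W\psi_v(\sigma)$ is independent of $v\in\calS_A$.
\end{lemma}
\begin{proof}
Fix $\ell$, $\iota$ and $\T$, and let $j$ and $j'$ correspond to $\iota$ and $\iota\sigma$. The points $\iota t_vj^{-1}$ and $\iota\sigma t_vj'^{-1}$ of $\T$ are conjugate in $\G_\ell$, hence under the Weyl group. This says that $\psi_v(\sigma)\in Wj^{-1}j'$.
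\end{proof}

Define $\Pi=W\cdot\psi_v(\Gal_\QQ)$, and let $k_A$ be the fixed field of $\psi_v^{-1}(W)$. By the lemma, neither depends on $v\in\calS_A$.

\section{Local representations and the proof of Theorem~\ref{T:Galois}}\label{S:local}

\begin{prop}\label{P:sieve}
For each number field $L$, we have $\psi_v(\Gal_L)\supseteq W$ for almost all $v\in\calS_A$.
\end{prop}
\begin{proof}
We may assume that $W\neq1$, and that $L$ is Galois over $\QQ$ and contains $\calW_{v_0}$ for some $v_0\in\calS_A$. Let $\Gamma_\ell$ be the image of $\Gal_K$ in $\G_\ell^{\mathrm{ad}}(\QQ_\ell)$. Larsen's theorem on compatible systems \cite[Theorem~3.17]{Lar} says that, for $\ell$ in a set of Dirichlet density $1$, the inverse image of $\Gamma_\ell$ in the simply connected cover is a hyperspecial maximal compact subgroup. Let $\Lambda$ be the infinite set of sufficiently large such primes that split completely in $L$.

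Take $\ell\in\Lambda$. The group $\G_\ell$ is split, and the hyperspecial subgroup defines a split model $\calG_\ell$ of $\G_\ell^{\mathrm{ad}}$ over $\ZZ_\ell$. Since $\Gamma_\ell$ normalizes that subgroup, it lies in $\calG_\ell(\ZZ_\ell)$. The image of the reduction $r_\ell\colon\Gal_K\to\calG_\ell(\FF_\ell)$ contains the commutator subgroup $S_\ell$ of $\calG_\ell(\FF_\ell)$, which is a product of simple groups of Lie type in characteristic $\ell$.

Let $\Lambda_0\subseteq\Lambda$ be finite, and let $H$ be the image of $\prod_{\ell\in\Lambda_0}r_\ell$. The group $[H,H]$ lies in $\prod S_\ell$ and surjects onto each factor. Distinct factors share no composition factor, so $H\supseteq\prod S_\ell$.

For each $\ell\in\Lambda$, choose a split maximal torus of $\calG_\ell$ and let $\T$ be the corresponding torus of $\G_\ell$. Choose $\iota$ and $j$ as in Proposition~\ref{P:compatible}, and use $j$ to identify the Weyl groups. Fix a conjugacy class $C$ of $W$. The maximal tori of the special fiber of $\calG_\ell$ are classified by conjugacy classes of $W$. Let $R_\ell\subseteq\calG_\ell(\FF_\ell)$ be the set of regular semisimple elements lying in a torus of class $C$. By \cite[Lemma~3.2]{Zyw}, the proportion of any coset of $S_\ell$ that lies in $R_\ell$ is $|C|/|W|+O(1/\ell)$, which is at least $1/(2|W|)$. By Chebotarev's theorem, the places $v$ with $r_\ell(\Frob_v)\notin R_\ell$ for all $\ell\in\Lambda_0$ have density at most
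\[
\Big(1-\frac1{2|W|}\Big)^{|\Lambda_0|}.
\]
So for almost all $v\in\calS_A$ there is an $\ell\in\Lambda$ with $r_\ell(\Frob_v)\in R_\ell$.

Take such $v$ and $\ell$. The image of $\Frob_v$ in $\calG_\ell(\ZZ_\ell)$ lies in a maximal torus of $\calG_\ell$ whose special fiber has class $C$. The transporter of two maximal tori is smooth, so this torus is conjugate to the split one over an unramified extension, and its generic fiber again has class $C$; compare \cite[Lemma~5.1]{Zyw}. Thus $\rho_\ell(\Frob_v)$ has a conjugate $t\in\T(\Qbar_\ell)$ with $\phi(t)=y^{-1}(t)$, where $y\in C$ and $\phi\in\Gal_{\QQ_\ell}$ is a Frobenius element. After conjugating by $W$, we may take $t=\iota t_vj^{-1}$. The characters of $\T$ are defined over $\QQ_\ell$, so $\psi_v(\iota^{-1}\phi\iota)=y$. Moreover $\iota^{-1}\phi\iota\in\Gal_L$, because $\ell$ splits completely in $L$.

Hence, for almost all $v$, the subgroup $\psi_v(\Gal_L)\cap W$ meets every conjugacy class of $W$. By Jordan's lemma it equals $W$.
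\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Galois}]
For almost all $v$, Proposition~\ref{P:sieve} gives $\psi_v(\Gal_\QQ)=\Pi$ and $\psi_v(\Gal_L)=W$. This is (i). For these $v$, the irreducible factors of $P_v$ correspond to the orbits $O$, and have degree $|O|$ and multiplicity $m_O$. Choose $\pi\in t_v(O)$, and put $B_O=B_\pi$ and $i_O=m_O/\ind(\pi)$. Part (ii) follows from Lemma~\ref{L:absolute}, together with the fact that $\ind(\pi)=1$ when all slopes are $0$ or $1$.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

In this section $A$ is absolutely simple of dimension $g$, and $K$ is any global field.

\subsection{Proof of (i)}
Put $q=|\FF_v|$ and $Q=\prod_\sigma\sigma(Q_v)\in\ZZ[x]$, so that $P_v=Q^m$. By hypothesis $D\otimes\QQ_p\cong M_m(E\otimes\QQ_p)$. Hence $A_v[p^\infty]$ is isogenous to $H^m$ for a $p$-divisible group $H$ over $\FF_v$ whose Frobenius has characteristic polynomial $Q$. In particular $g/m=\dim H$ is an integer.

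Let $\pi$ be a root of $Q$ of multiplicity $\nu$. By \S\ref{SS:Weil}, it suffices to show that $\ind(\pi)$ divides $\nu$. A place $w\mid p$ of $\QQ(\pi)$ corresponds to an irreducible factor of $Q$ over $\QQ_p$. This cuts out an isogeny factor of $H$ with height $\nu[\QQ(\pi)_w:\QQ_p]$ and the single slope $s_w(\pi)$. The product of these two numbers is its dimension, an integer. So $\nu$ kills the invariants above $p$.

It remains to show that $\nu$ is even when $\pi=\pm\sqrt q$. If $q$ is a square, then the invariant at $p$ is $1/2$, and we are done. Otherwise the product of the roots of $Q$ is $(-1)^\nu q^{g/m}$. This product is the value at $\Frob_v$ of the character $\prod_\sigma\det U_\sigma$ of $\G_\ell$, whose $m$-th power is $\chi^g$. Since $\G_\ell$ is connected, the character equals $\chi^{g/m}$. Hence $\nu$ is even. \qed

\subsection{Number fields}\label{SS:number fields}
The next theorem is due to Cureton and Thorner, with $\theta=31/32$, following OpenAI's treatment of Hecke $L$-functions over $\QQ(\sqrt{-3})$. See the introduction and main theorem of Liu \cite{Liu}.

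\begin{thm}\label{T:zeros}
There is a constant $1/2\leq\theta<1$ such that no Dedekind zeta function has a zero with real part greater than $\theta$.
\end{thm}

Let $M/M_0$ be a Galois extension of number fields with group $G$, let $d_M$ be the absolute discriminant of $M$, and let $C\subseteq G$ be stable under conjugation. Insert Theorem~\ref{T:zeros}, in place of the Riemann hypothesis, into the explicit formula of Lagarias and Odlyzko \cite{LO}. This shows that the number of primes of $M_0$ of norm at most $x$ with Frobenius in $C$ is
\begin{equation}\label{E:Cheb}
\frac{|C|}{|G|}\li(x)+O\big(x^\theta(\log d_M+[M:\QQ]\log x)\big).
\end{equation}
We count irreducible factors by averaging numbers of roots over primes, as Breuillard and Varj\'u \cite{BV} do for random polynomials.

\begin{prop}\label{P:number}
If $K$ is a number field, then $\Gal_\QQ$ is transitive on $\calW_v$ for almost all $v$.
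\end{prop}
\begin{proof}
Let $L$ be a Galois number field containing $E$ and $\calW_{v_0}$ for some $v_0\in\calS_A$. For $v\in\calS_A$, let $\nu(v)$ be the number of $\Gal_L$-orbits on $\calW_v$, and let $\nu_\ell(v)$ be the number of distinct roots of $P_v$ in $\QQ_\ell$. By Lemma~\ref{L:weights}, the $e$ polynomials $\sigma(Q_v)\in L[x]$ are separable and pairwise coprime. So $\nu(v)\geq e$. If equality holds, then they are all irreducible and $\Gal_\QQ$ is transitive on $\calW_v$.

Let $\calS(x)$ be the set of $v\in\calS_A$ of prime norm at most $x$; its cardinality is asymptotic to $\li(x)$. Put $z=(\log x)^{2/(1-\theta)}$, and let $\Lambda$ be the set of primes in $(z,2z]$ that split completely in $L$. We average $\nu_\ell(v)$ over $\calS(x)\times\Lambda$ in two ways, as $x\to\infty$.

First fix $v\in\calS(x)$. The field $L(\calW_v)$ has bounded degree, and the product of its ramified primes is $x^{O(1)}$. So the logarithm of its discriminant is $O(\log x)$. Apply \eqref{E:Cheb} to $L(\calW_v)/\QQ$ at $z$ and $2z$; the error is $O(z^{(1+\theta)/2})$. By Burnside's lemma, the mean of $\nu_\ell(v)$ over $\Lambda$ is $\nu(v)+o(1)$, uniformly in $v$.

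Now fix $\ell\in\Lambda$. The group $\G_\ell$ is split, so we can use \cite[Proposition~2.10 and Lemma~5.1]{Zyw}, which are unconditional. For each conjugacy class $C$ of the Weyl group $W$ of $\G_\ell$, they provide a conjugation-stable subset of $\Gal(K(A[\ell])/K)$ of relative size $|C|/|W|+O(1/\ell)$. These subsets are disjoint. If $v\in\calS(x)$ is prime to $\ell$ and $\Frob_v$ lies in the subset attached to $C$, then $\Gal_{\QQ_\ell}$ acts on $\calW_v\cong\Omega$ through the group generated by an element of $C$. The degree of $K(A[\ell])$ and the logarithm of its discriminant are $\ell^{O(1)}=(\log x)^{O(1)}$. By \eqref{E:Cheb}, Burnside's lemma and Lemma~\ref{L:weights}(i), the mean of $\nu_\ell(v)$ over $\calS(x)$ is $e+o(1)$, uniformly in $\ell$.

The non-negative integers $\nu(v)-e$ therefore have mean $o(1)$ over $\calS(x)$, so almost all of them vanish.
\end{proof}

\subsection{Proof of (ii) and (iv)}
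If $A$ is not minuscule, then (iv) follows from Lemma~\ref{L:weights}(ii). Suppose that $A$ is minuscule. Then $\Gal_\QQ$ is transitive on $\calW_v$ for almost all $v$. For number fields this is Proposition~\ref{P:number}. For function fields it follows from Proposition~\ref{P:sieve} and Lemma~\ref{L:weights}(i), since $\Gal_\QQ$ permutes the $\sigma(Q_v)$ transitively. So, for almost all $v$ and any $\pi\in\calW_v$,
\begin{equation}\label{E:power}
A_v\ \text{is isogenous to}\ B_\pi^{\,m/\ind(\pi)},
\end{equation}
and $B_\pi$ is absolutely simple by Lemma~\ref{L:absolute}. This proves (iv).

In the situation of (ii), $A$ is minuscule by Lemma~\ref{L:weights}(iii). We also have $\ind(\pi)=1$ for almost all $v$. This follows from (i) for number fields, and from the slopes being $0$ and $1$ for ordinary $A$. \qed

\subsection{Proof of (iii)}
By (ii) and (iv), we may assume that $K$ has characteristic $p$ and that $A$ is minuscule. By \eqref{E:power}, we must study the distribution of $\ind(\pi)$.

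Let $Y$ be a smooth curve with function field $K$ over which $A$ has good reduction and constant Newton polygon. Let $b$ be a common denominator of the slopes, fix $p^{1/b}\in\Qbar_p$, and put $\deg v=[\FF_v:\FF_p]$. The convergent $F$-isocrystal of $A$ on $Y$ has a slope filtration, and unit-root $F$-isocrystals correspond to continuous $p$-adic representations of $\pi_1(Y)$; see \cite[\S\S3--4 and \S9]{Ked}. Twisting the graded piece of slope $s$ by $p^{-s}$ therefore gives a representation $r_s$ of $\pi_1(Y)$ over $\QQ_p(p^{1/b})$. The roots of $P_v$ in $\Qbar_p$ of slope $s$ are the eigenvalues of $p^{s\deg v}r_s(\Frob_v)$.

Let $\Gamma$ be the image of $\pi_1(Y)$ under $(\deg\bmod b,(r_s)_s)$. It is a compact $p$-adic analytic group. For $\gamma=(j,(\gamma_s)_s)\in\Gamma$ with $0\leq j<b$, let $R_s(\gamma)$ be the characteristic polynomial of $p^{sj}\gamma_s$. The roots of $R_s(\Frob_v)$ are the roots of $P_v$ of slope $s$, divided by an integral power of $p$. So $R_s(\Frob_v)\in\QQ_p[x]$, and by continuity $R_s(\gamma)\in\QQ_p[x]$ for all $\gamma$.

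Let $\varepsilon(\gamma)$ be the least common denominator of the numbers $s\deg R$, where $s$ runs over the slopes and $R$ over the irreducible factors of $R_s(\gamma)$ in $\QQ_p[x]$. For $v\in\calS_A$ as in \eqref{E:power}, we have $\varepsilon(\Frob_v)=\ind(\pi)$. Real places cause no difficulty: a real $\pi$ is rational because $-1\notin\Phi_v$, and then its invariant at $p$ is already $1/2$. By Chebotarev's theorem, it now suffices to show that each level set of $\varepsilon$ has rational Haar measure and a boundary of measure $0$.

Partition $\Gamma$ into cosets of a small uniform open subgroup. The exponential map identifies each coset with $\ZZ_p^N$. Under this identification Haar measure becomes a rational multiple of the standard measure, and the coefficients of the $R_s$ become convergent power series. The factorization type of a monic polynomial over $\QQ_p$ is a semialgebraic condition on its coefficients. So the level sets of $\varepsilon$ are subanalytic, and subanalytic subsets of $\ZZ_p^N$ have rational measure \cite{DvdD}.

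On each coset, the number of distinct roots of $R_s(\gamma)$ takes its maximal value outside the zero set of a non-zero power series. That zero set has measure $0$. Outside it, the square-free part of $R_s(\gamma)$ varies continuously, so its factorization type is locally constant by Krasner's lemma. Thus $\varepsilon$ is locally constant outside a closed set of measure $0$. \qed

\medskip
Corollary~\ref{C:main} follows from (iii), (iv) and Lemma~\ref{L:absolute}.

\section{Proof of Theorem~\ref{T:dim}}\label{S:dim}

The ``only if'' assertions follow from Theorem~\ref{T:examples}(i) and (iii), which are proved in \S\ref{S:examples}. Here we prove the ``if'' assertions. Let $A$ be absolutely simple over a function field, with $2g=emn$ as in \eqref{E:decomp}.

\subsection{Representations of small dimension}
Gabber classified the irreducible representations of semisimple Lie algebras of prime dimension \cite[Theorem~1.6]{Katz}. They are the symmetric powers for $\mathfrak{sl}_2$, the standard representations of $\mathfrak{sl}$ and $\mathfrak{so}$, and the $7$-dimensional representation of $G_2$. So in odd prime dimension, being non-minuscule is equivalent to being self-dual. In that case $0$ is a weight and all weights have multiplicity one. We also need dimension twice a prime.

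\begin{lemma}\label{L:Lie}
Let $U$ be an irreducible, symplectic, non-minuscule representation of a simple Lie algebra of rank $r\geq2$. If $\dim U=2g$ with $g$ prime, then $g=7$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the highest weight, $\alpha^\vee$ the highest coroot and $h$ the Coxeter number. Put $a=\langle\lambda,\alpha^\vee\rangle\geq2$. The prime $g$ divides one of the factors in the numerator of Weyl's dimension formula, so
\begin{equation}\label{E:Weyl}
\dim U\leq2(a+h-1).
\end{equation}
The weights $\lambda-i\alpha$ with $0\leq i\leq a/2$ have distinct lengths, so at least $(a+1)/2$ lengths occur. Since $U$ is symplectic, $0$ is not a weight, and the type is $A_r$ $(r\geq5)$, $B_r$ $(r\geq5)$, $D_r$ $(r\geq6)$, $E_7$ or $C_r$. In types $B$ and $D$, the coordinates of all weights are halves of odd integers. See \cite[VIII, \S7.5 and Table~1]{Bou}.

In the first four types, each length that occurs is shared by at least $2h$ weights. For $B_r$, $D_r$ and $E_7$, the orbits have at least $2^r$, $2^{r-1}$ and $56$ elements. For $A_r$, an orbit either has at least $r(r+1)/2$ elements, or has $r+1=h$ elements and differs from its negative. Hence $\dim U\geq h(a+1)$. This contradicts \eqref{E:Weyl}, because $(h-2)(a-1)>0$.

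In type $C_2$ every orbit has $4$ or $8$ elements. So $\dim U=4$ and $U$ is minuscule, which is excluded.

In type $C_r$ with $r\geq3$, we have $h=2r$, and $\lambda=(\lambda_1,\lambda_2,\dots)$ is a partition of an odd number greater than $1$. Every orbit has at least $h$ elements. If $\lambda_1\geq2$, then $(2,1,0,\dots)$ is a weight, and its orbit has $4r(r-1)\geq4h$ elements. Then $\dim U\geq4h+h(a-1)/2$, again contradicting \eqref{E:Weyl}. So $\lambda_1=1$ and $a=2$. Now $(1,1,1,0,\dots)$ and $(1,0,\dots)$ are weights, which gives $8\binom r3+2r\leq\dim U\leq4r+2$. This forces $r=3$ and $\dim U=14$.
\end{proof}

\subsection{Constraints from slopes}

\begin{lemma}\label{L:slopes}
Suppose that $m=1$.
\begin{enumerate}
\item If the derived group of $\G_\ell$ acts on $U_\sigma$ through the representation $\Sym^{n-1}$ of $\SL_2$, then $n\leq e+1$.
\item Let $\lambda\in\Omega$ have multiplicity one and a $\Pi$-orbit with at most two elements. Then $\lambda$ is not the midpoint of two distinct elements of $\Omega$.
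\end{enumerate}
\end{lemma}
\begin{proof}
Fix $v\in\calS_A$. In (i) we may assume $n\geq2$. The roots of $Q_v$ form a geometric progression whose ratio is not a root of unity. By Kronecker's theorem, $A_v$ has $n$ distinct slopes at some place $w\mid p$ of $E$. Each has multiplicity $f=[E_w:\QQ_p]$, so each is a multiple of $1/f$ in $[0,1]$. Thus $n\leq f+1\leq e+1$.

In (ii), $\pi=t_v(\lambda)$ is a simple root of $P_v$ of degree at most $2$. So $B_\pi$ is an elliptic curve and $\pi\neq\bar\pi$. The ratio $\pi/\bar\pi\in\Phi_v$ is not a root of unity, so the curve is ordinary and each slope of $\pi$ is $0$ or $1$. Suppose $\pi^2=\pi'\pi''$ with $\pi',\pi''\in\calW_v$. Since all slopes lie in $[0,1]$, the numbers $\pi'$ and $\pi$ have the same slopes. Hence $\pi'=\pi$.
\end{proof}

\subsection{Proof of (i)}
Assume that $m=1$, and that $g\in\{1,4\}$ or $g$ is a prime other than $7$. By Corollary~\ref{C:main}, we must show that $A$ is minuscule; for $g\leq4$ this is also in \cite{BJ}. Suppose it is not. Then $n\geq3$, so $(e,n)$ is $(1,2g)$ or $(2,g)$. If $E$ is totally real, the Weil pairing makes each $U_\sigma$ symplectic.

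Let $g=4$. The only non-minuscule irreducible representation of dimension $4$ is $\Sym^3$ of $\SL_2$. The only symplectic one of dimension $8$ is $\Sym^7$. Both are excluded by Lemma~\ref{L:slopes}(i).

Let $g$ be prime and $e=1$, and write $U=U_\sigma$. By Lemmas~\ref{L:Lie} and~\ref{L:slopes}(i), the derived group is not almost simple over $\Qbar_\ell$. So it has two factors, and $U=U'\otimes U''$ with $\dim U'=2$ and $\dim U''=g$. The representation $U''$ is not minuscule, so $g$ is odd. By Gabber's theorem, exactly two weights of $U$ are trivial on the second factor. They have multiplicity one, and each is the midpoint of two distinct weights. The group $\Pi$ cannot exchange the two factors, since $\Omega$ has $2$ distinct restrictions to the first and $g$ to the second. So $\Pi$ preserves this pair of weights, contradicting Lemma~\ref{L:slopes}(ii).

Finally, let $g$ be prime and $e=2$. Then $n=g$ is odd, so $E$ is imaginary quadratic and $U_{\bar\sigma}\cong U_\sigma^\vee\otimes\chi$. By Gabber's theorem, $U_\sigma$ and $U_{\bar\sigma}$ are isomorphic as representations of the derived group. Each has exactly one weight that is trivial on the derived group; it has multiplicity one there and is a midpoint. These two weights are distinct, since otherwise the central characters would agree and we would have $U_\sigma\cong U_{\bar\sigma}$. They form a $\Pi$-stable set, again contradicting Lemma~\ref{L:slopes}(ii). \qed

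\subsection{Proof of (ii)}
Let $g$ be $1$ or a prime, and let $A$ be non-isotrivial with $m\geq2$. In view of (i), it suffices to show that $\calV$ has density $0$. We have $n\geq2$ and $2g=emn$. So $g$ is prime and $e=1$, and hence $m=2$ and $n=g$.

Suppose $g$ is odd. The involution $\lambda\mapsto\chi-\lambda$ preserves the weights of $U_\sigma$ with their multiplicities, so $\chi/2$ is a weight. It is fixed by $W$. Thus $A$ is not minuscule, and Theorem~\ref{T:main}(iv) applies.

Suppose $g=2$, and let $v\in\calS_A$. The ratio of the two roots of $Q_v$ is not a root of unity. So $A_v$ has two distinct slopes, each of multiplicity $2$, and they must be $0$ and $1$. Then $\ind(\pi)=1$, and $A_v$ is isogenous to the square of an elliptic curve. \qed

\section{Tensor powers of Tate modules}\label{S:tensor}

Fix an imaginary quadratic field $M_0$ in which $p=u\bar u$ splits. Let $F$ be a totally real field in which $p$ is unramified, and put $M=FM_0$. For a place $w\mid u$ of $M$, let $f_w$ be its residue degree.

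Given an integer weight and rational slopes at the places $w\mid u$, there is a Weil $q$-number $\gamma\in M$ with these data for some power $q$ of $p$. One takes a product of a power of $p$ and of quotients $x/\bar x$, where $x$ generates a power of a prime above $u$. If $\FF_q\subseteq K$, let $M_\ell(\gamma)$ be $M\otimes\QQ_\ell$ with $\Frob_v$ acting as $\gamma^{[\FF_v:\FF_q]}$.

\begin{prop}\label{P:tensor}
Let $A_0$ be an abelian variety over a global field $K\supseteq\FF_q$, on which $M$ acts up to isogeny. Fix $\ell\neq p$, an integer $k\geq1$, and a Weil $q$-number $\gamma\in M$ of weight $1-k$. Suppose that
\[
0\leq ks+s_w(\gamma)\leq1
\]
for every $w\mid u$ and every slope $s$ of $A_0$ at $w$. Then over some finite extension of $K$ there is an abelian variety $C$ with
\[
V_\ell(C)\cong\big(V_\ell(A_0)^{\otimes k}\otimes M_\ell(\gamma)\big)^{\oplus r}
\]
for some $r\geq1$, the tensor products being over $M\otimes\QQ_\ell$. If all the numbers $f_ws$ and $f_ws_w(\gamma)$ are integers, one can take $r=1$.
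\end{prop}

The proof is in the spirit of B\"ultel's construction \cite{Bul}. The first step, changing a signature by a $p$-power isogeny, is a device of Helm \cite{Helm} and of Tian and Xiao \cite{TX}.

\begin{proof}
We enlarge $K$ freely. Replace $F$ by its compositum with a totally real field of sufficiently divisible degree in which $p$ is inert, and extend the coefficients of $A_0$ accordingly. This reduces us to the integral case.

Let $a_w/f_w$ and $b_w/f_w$ be the least and greatest slopes of $A_0$ at $w$, and put $c_w=ka_w+f_ws_w(\gamma)$. The hypothesis says that
\[
c_w\geq0\quad\text{and}\quad c_w+k(b_w-a_w)\leq f_w.
\]
Let $I_w$ be the set of embeddings $M\to\Qbar_p$ inducing $w$, and let $I=\bigcup_{w\mid u}I_w$. We identify these embeddings with homomorphisms $\calO_M\to\FFbar_p\subseteq\Kbar$; Frobenius permutes $I_w$ cyclically. Choose disjoint subsets $J_0,J_1,\dots,J_k$ of $I$ with
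\[
|J_0\cap I_w|=c_w,\qquad|J_j\cap I_w|=b_w-a_w\quad(1\leq j\leq k).
\]
For $j\geq1$, choose also $J_j'\subseteq I\smallsetminus J_j$ with $|J_j'\cap I_w|=a_w$. Put $J_0'=J_0$. Let $h$ be the rank of $V_\ell(A_0)$ over $M\otimes\QQ_\ell$.

\smallskip
\emph{Step 1: changing the signature.} For $1\leq j\leq k$ we construct an abelian variety $A_j$, $M$-linearly isogenous to $A_0$. It will have an action of $\calO_M$ and a polarization of degree prime to $p$ inducing complex conjugation on $M$. The $\tau$-eigenspace of its Lie algebra will have dimension $h$ for $\tau\in J_j'$, and dimension $0$ for $\tau\in I\smallsetminus(J_j\cup J_j')$.

We may assume that $\calO_M$ acts on $A_0$. Choose a polarization inducing complex conjugation on $M$ \cite[\S9]{Kot}. Let $N=\bigoplus_\tau N_\tau$ be the rational contravariant Dieudonn\'e module of $A_0$ over $\Kbar$, with Frobenius $\Fr$. Fix $w$, drop it from the notation, and identify $I_w$ with $\ZZ/f\ZZ$ so that $\Fr N_{i-1}=N_i$. Define $\phi_i\colon N_{i-1}\to N_i$ to be $p^{-1}\Fr$ if $i\in J_j'$, and $\Fr$ otherwise. The operator $\phi=\phi_f\cdots\phi_1=p^{-a}\Fr^f$ on $N_0$ has slopes in $[0,b-a]$. By the Dieudonn\'e--Manin classification, there is a lattice $\calL_0\subseteq N_0$ with
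\[
p^{b-a}\calL_0\subseteq\phi\calL_0\subseteq\calL_0.
\]
For $1\leq i\leq f$, put $\nu(i)=|J_j\cap\{1,\dots,i\}|$ and
\[
\calL_i=\phi_i\cdots\phi_1\big(p^{-\nu(i)}\calL_0\cap\phi^{-1}\calL_0\big).
\]
Then $\calL_f=\calL_0$. We have $p\calL_i\subseteq\Fr\calL_{i-1}\subseteq\calL_i$ for $i\in J_j$, and $\Fr\calL_{i-1}=p\calL_i$ for $i\in J_j'$. For all other $i$, we have $\Fr\calL_{i-1}=\calL_i$.

Do this for each $w\mid u$, and for $\tau\in I$ let $\calL_{\bar\tau}\subseteq N_{\bar\tau}$ be the dual of $\calL_\tau$ under the polarization. The sum $\calL$ of all these lattices is a self-dual, $\calO_M$-stable Dieudonn\'e module. It defines $A_j$. Since $\calL/\Fr\calL$ is the cotangent space, $A_j$ has the required signature.

\smallskip
\emph{Step 2: lifting.} Let $R$ be a complete discrete valuation ring with uniformizer $p$ and residue field $K$. By Serre--Tate theory, lifting $A_j$ with its action and polarization to $R/p^i$ amounts to lifting $A_j[u^\infty]$ with its action of the \'etale algebra $\calO_F\otimes\ZZ_p$. By Grothendieck--Messing theory, passing from $R/p^i$ to $R/p^{i+1}$ amounts to lifting a direct summand in each $\tau$-eigenspace, which is always possible; compare \cite[\S5]{Kot}. The polarization makes the resulting formal lift algebraic. We obtain an abelian scheme $\mathcal A_j$ over $R$ with the same signature.

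Identify an algebraic closure of $R[1/p]$ with $\CC$. For $0\leq j\leq k$, let $Z_j$ be an abelian variety over $\Qbar_p$ with complex multiplication by $M$, whose CM type meets $I$ exactly in $J_j'$. It has good reduction. By the Shimura--Taniyama formula \cite{Tate}, the Frobenius $\pi_j\in M$ of its reduction has slope $|J_j'\cap I_w|/f_w$ at $w$. Taking the reductions over a common finite field, we see that $\pi_0/(\pi_1\cdots\pi_k)$ has weight $1-k$ and slope $(c_w-ka_w)/f_w=s_w(\gamma)$ at $w$. By Kronecker's theorem, it defines the same Galois character as $\gamma$ on an open subgroup.

\smallskip
\emph{Step 3: the tensor product.} Taking tensor products and inverses over $M$, form the polarizable rational Hodge structure
\[
H=H_1(Z_0)\otimes\bigotimes_{j=1}^k\big(H_1(\mathcal A_j)\otimes H_1(Z_j)^{-1}\big).
\]
Let $\tau\in I$. The $\tau$-part of the $j$-th bracket has type $(0,0)$ if $\tau\notin J_j$. If $\tau\in J_j$, its types are among $(0,0)$ and $(-1,1)$. The latter case occurs for at most one $j\geq1$, and then $\tau\notin J_0$, so that $H_1(Z_0)_\tau$ has type $(0,-1)$. Hence only the types $(-1,0)$ and $(0,-1)$ occur in $H_\tau$, and by conjugation the same holds for $H_{\bar\tau}$. Therefore $H\cong H_1(\widetilde C)$ for a complex abelian variety $\widetilde C$. It is defined over a finite extension of $R[1/p]$.

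This isomorphism is a Hodge class in a tensor construction on the homology of abelian varieties. By Deligne's theorem it is absolutely Hodge, so its $\ell$-adic realization commutes with an open subgroup of the Galois group \cite[Proposition~2.9 and Theorem~2.11]{Del}. Thus $V_\ell(\widetilde C)$ is unramified over a finite extension. By the criterion of N\'eron--Ogg--Shafarevich \cite[\S7.4]{BLR}, $\widetilde C$ has good reduction there. Its reduction $C$ is defined over a finite extension of $K$ and has the required Tate module.
\end{proof}

\begin{cor}\label{C:tensor}
Let $d=2a+1$, and let $A_0/K$ be an abelian variety with slopes in $[a/d,(a+1)/d]$. Over a finite extension of $K$, some multiple of $V_\ell(A_0)^{\otimes d}\otimes\chi^{-a}$ is the Tate module of an abelian variety. Here the tensor product is over $\QQ_\ell$.
\end{cor}
\begin{proof}
Apply the proposition to $A_0\otimes\calO_{M_0}$, with $F=\QQ$, $k=d$ and $\gamma=q^{-a}$.
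\end{proof}

\section{Proof of Theorem~\ref{T:examples}}\label{S:examples}

We enlarge $K$ freely, and always so that the monodromy groups involved are connected. In each example we choose an irreducible constituent $U$ of $V_\ell(C)\otimes\Qbar_\ell$, with $C$ supplied by \S\ref{S:tensor}. We let $A$ be a simple factor of $C$ in which $U$ occurs. By \S\ref{S:background}, $A$ is absolutely simple, $n=\dim U$, and $E$ is the field generated by the Frobenius traces on $U$. We will always have $n>1$, so $A$ is not isotrivial. All the arguments apply unchanged over any finite extension of $K$.

\subsection{Endomorphism algebras}

\begin{lemma}\label{L:Brauer}
Suppose that $E$ is totally real and that each $U_\sigma$ has a non-zero alternating form with multiplier $\chi$. Suppose also that for each finite place $\lambda\nmid p$ of $E$, there is a semisimple Galois representation over $E_\lambda$ with Frobenius polynomials $Q_v$. Then $D$ splits at all places not above $p$.
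\end{lemma}
\begin{proof}
The $\lambda$-adic Tate module of $A$ is the sum of $m$ copies of the given representation, so $D\otimes_EE_\lambda\cong M_m(E_\lambda)$. Suppose $D$ ramifies at a real place. Then it is a totally definite quaternion algebra, and the Rosati involution is the standard one. The Weil pairing on $\Qbar_\ell^{\,2}\otimes U_\sigma$ is then invariant under $\SL_2$. So it is the product of the determinant form and a symmetric form on $U_\sigma$ with multiplier $\chi$. This contradicts Schur's lemma.
\end{proof}

\begin{lemma}\label{L:rank two}
Let a number field $F$ of degree $\dim A_0$ act on $A_0/K$. Suppose that $A_0$ has two reductions with different Newton polygons. Then the two-dimensional eigenspaces $V_\sigma$ of $F$ on $V_\ell(A_0)\otimes\Qbar_\ell$ are irreducible.
\end{lemma}
\begin{proof}
The dimension of the commutant of $V_\sigma$ equals the dimension over $F$ of the centralizer of $F$ in $\End(A_0)\otimes\QQ$. So if one $V_\sigma$ is reducible, then all are, and the monodromy group is a torus. Then $A_0$ is isotrivial, and its Newton polygon is constant.
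\end{proof}

\subsection{Examples with endomorphism ring $\ZZ$}
We prove (ii), and (i) for $g=7$. Put $a=s-1$ and $d=2a+1$. In the moduli space of principally polarized abelian varieties of dimension $d$ in characteristic $p$, with level structure, consider the Newton stratum with slopes $a/d$ and $(a+1)/d$. It is non-empty and not supersingular, so its geometric $\ell$-adic monodromy is Zariski dense in the symplectic group \cite{Chai,CO}. By Hilbert irreducibility over $\FF_q(t)$ and the Frattini argument of \cite[\S10.6]{Ser}, some point of the stratum over a global field has the same $\ell$-adic image as the stratum. We obtain $A_0/K$ with these slopes and with monodromy group $\GSp_{2d}$.

Let $U$ be the primitive part of $\bigwedge^dV_\ell(A_0)$, twisted by $\chi^{-a}$. Corollary~\ref{C:tensor} supplies $C$, and hence $A$. The representation $U$ is absolutely irreducible, and symplectic with multiplier $\chi$. It has rational traces, and the same construction works over $\QQ_{\ell'}$ for every $\ell'\neq p$. So $E=\QQ$, and $D$ splits away from $p$ by Lemma~\ref{L:Brauer}. The local invariants sum to zero, so $D=\QQ$.

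The eigenvalues of $\Frob_v$ on $U$ are the numbers
\[
|\FF_v|^{-(i-1)/2}\,\pi_1\cdots\pi_i\qquad(i=1,3,\dots,d),
\]
where $\pi_1,\dots,\pi_i$ are taken from $i$ different conjugate pairs of Frobenius eigenvalues of $A_{0,v}$. For $v\in\calS_A$, each value of $i$ gives one $W$-orbit, and this orbit is stable under $\Gal_\QQ$. So $\Pi$ has exactly $s$ orbits on $\Omega$, and (ii) follows from Theorem~\ref{T:Galois}.

The group $\GSp_{2d}$ acts faithfully on $U$, so $A$ and $A_0$ have the same places of good reduction. The terms with $i=1$ show that $A_{0,v}$ is an isogeny factor of $A_v$ at each of them. For $s=2$ we have $\dim A_0=3$ and $\dim U=14$. So $\dim A=7$ and $\calV$ is empty.

\subsection{Examples of composite dimension}
We start from a curve in the Goren--Oort stratification \cite{GO,Gor} of a Hilbert modular variety.

\begin{lemma}\label{L:RM}
Let $F$ be a totally real field of degree $d$ whose only proper subfield is $\QQ$. Suppose that $p$ is unramified in $F$, and that $\p\mid p$ has odd residue degree $f=2a+1\geq3$. Then there is an abelian variety $A_0$ of dimension $d$ over a global field of characteristic $p$ with $\End(A_{0,\Kbar})\otimes\QQ=F$. Its slopes are $a/f$ and $(a+1)/f$ at $\p$, and $1/2$ at the other primes above $p$.
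\end{lemma}
\begin{proof}
The Hilbert modular variety of $F$ over $\FFbar_p$ is smooth of dimension $d$. At a geometric point, the Dieudonn\'e module is a sum of rank two modules $\calL_\tau$, and each map $\Fr\colon\calL_{\tau-1}\to\calL_\tau$ has cokernel of length one. The partial Hasse invariant $h_\tau$ is a section of a line bundle that vanishes exactly where $\Fr^2\calL_{\tau-1}=p\calL_{\tau+1}$. The common zeros of the $d$ sections $h_\tau$ are the superspecial points, which form a finite non-empty set.

Index the $\tau$ above $\p$ by $\ZZ/f\ZZ$. By counting equations, there is a curve through a superspecial point on which every $h_\tau$ other than $h_0$ vanishes, while $h_0$ is not identically zero. Descend this curve to a finite field, and let $A_0$ be the generic fiber. At the primes other than $\p$, its slope is $1/2$.

At $\p$ we have $\Fr^{2a}\calL_0=p^a\calL_{-1}$ and $\Fr^{2a}\calL_1=p^a\calL_0$. So $\phi=p^{-a}\Fr^f$ maps $\calL_0$ onto $\Fr\calL_{-1}$, which has colength one in $\calL_0$. Moreover $\phi^2\calL_0\not\subseteq p\calL_0$, because $\Fr^2\calL_{-1}\not\subseteq p\calL_1$. Thus $\phi$ is not nilpotent modulo $p$, and its slopes are $0$ and $1$. This gives the slopes at $\p$.

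By Lemma~\ref{L:rank two}, the $V_\sigma$ are irreducible. Suppose their traces were rational. Then $A_0$ would be isogenous to a power of a simple variety with $e=1$, $n=2$ and $m\leq2$. Such a variety has dimension at most $2$, so it cannot have the slope $a/f$. Hence the traces generate $F$, and the $V_\sigma$ are pairwise non-isomorphic. Proposition~\ref{P:basic}(i) now gives the endomorphism algebra.
\end{proof}

Fields $F$ as in the lemma, with the splitting behavior required below, exist by weak approximation. One takes a polynomial with $d$ real roots, Galois group $S_d$, and a prescribed separable reduction modulo $p$. Note that $\det V_\sigma=\chi$, and that the highest weights $\lambda_\sigma$ of the $V_\sigma$ are distinct.

\smallskip
\emph{Even dimensions.} Let $g=2d$ with $d\geq3$. Choose $F$ of degree $d$ with a prime $\p\mid p$ of degree $3$ and at most one other prime above $p$. The slopes of $A_0$ lie in $[1/3,2/3]$. By Corollary~\ref{C:tensor} we may take $U=\Sym^3V_\sigma\otimes\chi^{-1}$. The highest weights $3\lambda_\sigma-\chi$ are distinct, so $E=F$. By Lemma~\ref{L:Brauer}, $D$ splits away from $p$.

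If $\Frob_v$ has eigenvalues $\alpha,\beta$ on $V_\sigma$, then its eigenvalues on $U$ are
\[
\alpha^2/\beta,\quad\alpha,\quad\beta,\quad\beta^2/\alpha.
\]
For all but finitely many $v$, their slopes at $\p$ are $0$, $1/3$, $2/3$ and $1$. So the rational Tate module of the \'etale part of $A_v[\p^\infty]$ has dimension $m$ over $F_\p$. The algebra $D\otimes_FF_\p$ acts on it and therefore splits. At most one place remains, so $D=F$ and $\dim A=2d$.

The group $\GL_2$ acts faithfully on $\Sym^3\otimes\det^{-1}$, so $A$ and $A_0$ have the same places of good reduction. The list of eigenvalues shows that $A_{0,v}$ is always an isogeny factor of $A_v$. Hence $\calV$ is empty.

\smallskip
\emph{Odd dimensions.} Let $g=(k+1)d$, with $k+1$ and $d=2a+1$ odd and $2\leq k<d$. Choose $F$ of degree $d$ with $p$ inert. Let $M=FM_0$, and let $w$ be its place above $u$. Choose $\gamma\in M$ of weight $1-k$ with $s_w(\gamma)=-ka/d$. Proposition~\ref{P:tensor} applies to $A_0\otimes\calO_{M_0}$ with $r=1$, since $ks+s_w(\gamma)\in\{0,k/d\}$. The constituents of $V_\ell(C)\otimes\Qbar_\ell$ of dimension $k+1$ are
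\[
U_\tau=\Sym^kV_{\tau|_F}\otimes\gamma_\tau\qquad(\tau\colon M\to\Qbar_\ell),
\]
where $\gamma_\tau$ is the $\tau$-component of $M_\ell(\gamma)$.

We claim that the $U_\tau$ are pairwise non-isomorphic. The restriction of $U_\tau$ to the derived group determines $\lambda_{\tau|_F}-\chi/2$, and hence $\tau|_F$. Also $\gamma_\tau/\gamma_{\bar\tau}$ has infinite order, because $s_w(\gamma/\bar\gamma)=k/d-1\neq0$. This proves the claim. Taking $U=U_\tau$, we get $E=M$. Since $U$ occurs only once in $V_\ell(C)\otimes\Qbar_\ell$, we have $m=1$. So $\dim A=(k+1)d=g$.

As $k$ is even, $\pi=\gamma^{[\FF_v:\FF_q]}|\FF_v|^{k/2}\in M$ is a root of $P_v$ at every place of good reduction. Its slopes at $w$ and $\bar w$ are $k/(2d)$ and $1-k/(2d)$, which are multiples of $1/d$. So $M$ splits the endomorphism algebra of $B_\pi$, and $\ind(\pi)$ divides $[M:\QQ(\pi)]$. Therefore $\dim B_\pi\leq d<g$, and $\calV$ is empty. This completes the proof of (i).

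\subsection{Two fourfolds}
Let $F$ be a real quadratic field in which $p$ is unramified, and let $M=FM_0$. Fix a place $w\mid u$ of $M$, of degree $f\in\{1,2\}$. If $f=1$, let $w'$ be the other place above $u$.

Choose a totally real quadratic extension $F'/F$ in which the primes above $p$ are inert. Take a fourfold with complex multiplication by the integers of $F'M_0$, whose CM type contains exactly one embedding above $u$, lying above $w$. Let $Z/\FFbar_p$ be its reduction. Then $Z[w^\infty]$ is a one-dimensional formal $\calO_{M_w}$-module of height $2$, and $Z[w'^\infty]$ is \'etale. After an isogeny that changes only $Z[\bar u^\infty]$, there is a polarization of degree prime to $p$ inducing complex conjugation on $M$.

The universal deformation of $Z[w^\infty]$ over $\FFbar_p[[t]]$ has generic slopes $0$ and $1/f$ \cite[\S4]{Dri74}. Deform $Z[w'^\infty]$ trivially and $Z[\bar u^\infty]$ by duality. Serre--Tate theory then gives a polarized abelian scheme with $\calO_M$-action over $\FFbar_p[[t]]$. Descend it to a finitely generated subalgebra. Restrict it to an irreducible curve passing through the point $t=0$ and through a point with the generic Newton polygon. We obtain a fourfold $A_0$ over a global field $K$, with slopes $0$ and $1/f$ at $w$ and slope $0$ at $w'$. It has a reduction $A_{0,v_0}$ with only one slope at each place of $M$ above $p$.

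Apply Proposition~\ref{P:tensor} with $k=1$, choosing $\gamma$ of weight $0$ with $s_w(\gamma)=(1-1/f)/2$ and $s_{w'}(\gamma)=1/2$. Take $U=V_\tau\otimes\gamma_\tau$, which is irreducible by Lemma~\ref{L:rank two}. Its slopes are as follows:
\begin{itemize}
\item if $f=2$, they are $1/4$ and $3/4$ at both $w$ and $\bar w$;
\item if $f=1$, they are $0$ and $1$ at $w$ and $\bar w$, and $1/2$ at $w'$ and $\bar w'$.
\end{itemize}
By Kronecker's theorem, the values of $\chi^{-1}\det U$ are roots of unity in $M$. By connectedness, $\det U=\chi$. So the traces on $U$ are totally real. Hence $E\subseteq F$, $m\leq2$, and $\dim A=em\leq4$.

\smallskip
\emph{Proof of} (iii). Take $p$ inert in $F$. A non-zero abelian variety with slopes in $\{1/4,3/4\}$ has dimension at least $4$. So $\dim A=4$ and $m=2$. For the same reason, $A_v$ is absolutely simple whenever it has the same slopes as $A$. This holds for all but finitely many $v$.

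\smallskip
\emph{Proof of} (iv). Take $p$ split in $F$. The slopes of $U$ differ at the two primes of $F$ above $p$, so $E=F$. As $n=2$, the variety $A$ is minuscule, and \eqref{E:power} holds for almost all $v$. For such $v$, the slopes show that $\ind(\pi)=2$ if $Q_v$ splits over $M_{w'}=\QQ_p$, and that $\ind(\pi)=1$ otherwise.

We may assume that $A_0$ is semistable. The field $M$ acts on the toric part of any reduction, so a non-zero toric part would give $A_0$ the slope $1$ at $w'$. Hence $A_0$ extends to an abelian scheme over the projective curve $Y$ with function field $K$. The \'etale group $A_0[w'^\infty]$ gives a representation
\[
r\colon\pi_1(Y)\to\GL_2(\QQ_p).
\]
The roots of $Q_v$ are the eigenvalues of $r(\Frob_v)$ multiplied by a power of $\gamma\in M_{w'}$. So $Q_v$ splits over $M_{w'}$ exactly when these eigenvalues lie in $\QQ_p$.

We claim that the image of $r$ contains an open subgroup of $\SL_2(\QQ_p)$. If it does not, its Lie algebra is solvable. After replacing $Y$ by a finite \'etale cover, $r$ is then triangular over $\Qbar_p$. Let $\eta$ be the ratio of its two diagonal characters. By Kronecker's theorem, $\eta(\Frob_{v_0})$ is a root of unity. Since $Y$ is projective, class field theory shows that $\Frob_{v_0}$ topologically generates a subgroup of finite index in $\pi_1(Y)^{\mathrm{ab}}$. So $\eta$ has finite order. This is impossible, because for all but finitely many $v$ the two eigenvalues have slopes $0$ and $1$ at $w$.

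By the claim, the image of $r$ contains a non-empty open set of elements with distinct eigenvalues in $\QQ_p$. It also contains a non-empty open set of elements with irreducible characteristic polynomial. By Chebotarev's theorem, each of the cases $\ind(\pi)=2$ and $\ind(\pi)=1$ occurs with positive density. Since $\ind(\pi)$ divides $m$, we have $m=2$ and $\dim A=4$. Now \eqref{E:power} gives $0<\delta_1<1$. \qed

\end{document}
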